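\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Proposition]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\gn}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\textit{Step #1:}}

\begin{document}

\title{Shrinking a Handlebody:\\ Lagrangian Boundary Conditions Recover Instanton Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M=Y\cup_\Sigma H$ be an integral homology $3$-sphere, where $H$ is a disjoint union of handlebodies. We prove that the instanton Floer homology of $Y$ with the Lagrangian boundary condition determined by $H$ is isomorphic, over the integers, to Floer's instanton homology of $M$. This isomorphism was conjectured by Salamon and Wehrheim, and it is the first of the two steps in Salamon's program for the Atiyah--Floer conjecture. We show that the two chain complexes coincide once the metric on $H$ is made conformally small. The main tool is a gauge-invariant $L^3$ estimate that is uniform as the metric degenerates.
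\end{abstract}

\tableofcontents

\section{Introduction}

Cut a closed oriented $3$-manifold $M$ along a surface $\Sigma$ into two pieces $Y$ and $H$. A gauge theory on $M$ then gives rise to a boundary value problem on $\R\times Y$. One solves the four-dimensional equations there, and asks that at each time the boundary value extend to a solution of the three-dimensional equations on $H$. The analysis of these Lagrangian boundary conditions was developed by Wehrheim \cite{W1,W2} for the anti-self-dual (ASD) equations and by Nguyen \cite{N1,N2} for the Seiberg--Witten equations. Both were motivated by the expectation that the Floer homology of the boundary value problem is the Floer homology of $M$. In the ASD setting, the former was constructed by Salamon and Wehrheim \cite{SW}, and the expectation is a precise conjecture; see \cite[Remark 1.1]{SW} and \cite[Section 2]{W3}. In this paper, we prove the conjectured isomorphism.

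The conjecture comes from Salamon's program \cite{Sa} for the Atiyah--Floer conjecture \cite{At}. Given a Heegaard splitting $H_0\cup_\Sigma H_1$ of a homology sphere, the program compares the group $HF_*([0,1]\times\Sigma,\cL_{H_0}\times\cL_{H_1})$ first with the instanton homology of the closed manifold, and then with a symplectic Floer homology. Our result contains the first comparison. For nontrivial $SO(3)$ bundles, whose flat moduli spaces on $\Sigma$ are smooth, Atiyah--Floer isomorphisms were proved by Dostoglou--Salamon \cite{DS} for mapping tori and by Daemi--Fukaya--Lipyanskiy \cite{DFL} for admissible splittings. Related compactness theorems are due to Duncan \cite{Du} and Xu \cite{Xu}. These works do not treat the groups of \cite{SW}, for which the bundle is trivial and the connections on $\Sigma$ and $H$ may be reducible.

\bigskip\noindent\textit{Basic Setup and Main Results}\medskip

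Let $Y$ be a compact connected oriented $3$-manifold with boundary $\Sigma$, and let $H$ be a disjoint union of handlebodies such that $M=Y\cup_\Sigma H$ is an integral homology sphere. All connections are on the trivial $SU(2)$ bundle. Let $\cL=\cL_H$ be the space of connections on $\Sigma$ that extend to flat connections on $H$, and let $\cA(Y,\cL)$ be the space of connections on $Y$ with boundary value in $\cL$. Fix a metric $g$ on $Y$ and a small holonomy perturbation $h$ supported in the interior of $Y$. The gradient of the perturbed Chern--Simons functional $\cC=CS+h$ is
$$G(A)=*F_A+X(A),$$
where $X$ is the gradient of $h$. For a connection $\bA=A+\Phi\,dt$ on a cylinder, write $B=\partial_tA-d_A\Phi$. The group $HF_*(Y,\cL)$ is defined by counting solutions of
\begin{equation}\label{BVP}
B+G(A)=0\ \text{ on }\R\times Y,\qquad A(t)|_\Sigma\in\cL\ \text{ for all }t .
\end{equation}

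Extend $g$ smoothly to $M$. In Section \ref{SecWeights} we specify smooth functions $f=f_\eps:M\to[\eps,1]$ that equal $1$ on $Y$ and equal $\eps$ on $H$ outside a collar of width $\eps^8$. The perturbed ASD equation on $\R\times M$ for the metric $g_\eps=f^2g$ reads
\begin{equation}\label{ASD}
fB+G(A)=0 .
\end{equation}
Its energy is $E=\int e\,dt$, where $e(t)=\int_Mf|B|^2$. We call a finite energy solution of (\ref{ASD}) an \textit{$\eps$-trajectory}, and a finite energy solution of (\ref{BVP}) a \textit{$0$-trajectory}. Regular pairs $(g,h)$ are recalled in Section \ref{SecSetup}; they are the data used to define $HF_*(Y,\cL)$.

\medskip\noindent\textbf{Theorem A (Isomorphism).} \textit{Let $(g,h)$ be regular. For all sufficiently small $\eps>0$, the following hold.}
\begin{enumerate}\itshape
\item[(i)] Restriction to $Y$ is a grading-preserving bijection from the critical points of $\cC$ on $M$ to those on $\cA(Y,\cL)$, modulo gauge. All of them are nondegenerate.
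\item[(ii)] There are no nonconstant $\eps$-trajectories of index $\le0$. The $\eps$-trajectories of index one between irreducible critical points are regular. Modulo gauge and translation, they are in bijection with the $0$-trajectories having the same limits and energy.
\item[(iii)] A coherent orientation for $M$ induces one for $(Y,\cL)$, and the bijection in (ii) preserves signs.
\end{enumerate}
\textit{Thus the two Floer complexes coincide, and there is an isomorphism of $\Z/8$-graded groups}
$$HF_*(Y,\cL_H;\Z)\cong HF_*(Y\cup_\Sigma H;\Z).$$

The proof rests on the following estimate, in which nothing depends on $\eps$.

\medskip\noindent\textbf{Theorem B (Uniform Energy Quantization).} \textit{There are constants $\hbar,C>0$ such that the following holds for all small $\eps>0$ and all $r\in(0,1]$. If a solution of (\ref{ASD}) on $[-r,r]\times M$ has energy $E\le\hbar$, then}
$$e(0)\le\frac{CE}{r},\qquad \int_{-r/2}^{r/2}\Big(\|B\|_{L^3(M,g)}^3+\int_Mf|\nabla_tB|^2\Big)dt\le\frac{CE}{r^2}.$$

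The isomorphism in Theorem A is constructed for each regular pair. We do not prove that it commutes with continuation maps or with the products proposed in \cite{SW}, and we do not address the symplectic half of Salamon's program.

\bigskip\noindent\textit{Geometric Origins}\medskip

The Chern--Simons functional does not involve the metric, while replacing $g$ by $f^2g$ multiplies the $L^2$ density of a $1$-form by $f$. So (\ref{ASD}) is a family of gradient flows of a single functional. If we formally take $f$ to be the characteristic function of $Y$, then motion on $H$ costs no energy, the equation on $H$ becomes $F_A=0$, and we obtain (\ref{BVP}). The proposal to compare the two theories by degenerating a metric is due to Salamon and Wehrheim \cite{Sa,W3}.

The same formal picture holds for monopoles. The Chern--Simons--Dirac functional is invariant under $(g,\Psi)\mapsto(f^2g,f^{-1}\Psi)$, the $L^2$ density is again multiplied by $f$, and the formal limit is the boundary value problem of \cite{N2}. However, our main estimate uses the compactness of the space of flat connections on $H$ modulo gauge. Monopoles on $H$ have no such compactness, and we make no claim about that case.

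\bigskip\noindent\textit{Summary of Analytic Difficulties}\medskip

As $\eps\to0$, equation (\ref{ASD}) ceases to be elliptic on $\R\times H$, and the energy gives no direct control of $B$ there. Differentiating $e(t)$ twice produces a cubic term bounded by $\int_M|B|^3$, with no factor of $f$. We must therefore control an unweighted $L^3$ norm by weighted norms, and $L^3$ is the critical space for doing so. Proposition \ref{PropKey} gives such an estimate. It is modeled on Wehrheim's estimate for the $L^3(H)$ norm of a flat extension in terms of $L^2(\Sigma)$ data \cite[Lemma 1.6]{W2}, and our use of a mean value inequality also follows \cite{W2}. With this estimate, the analysis of bubbling reduces to the ordinary differential inequality $e''\ge-C(e+e^3)$.

A second difficulty is that Newton's method yields uniqueness only in a ball whose radius is a power of $\eps$, while compactness gives no rate of convergence. We avoid this by proving uniqueness separately, applying the same $L^3$ estimate to the difference of two solutions. The division of the proof into compactness, existence and uniqueness follows \cite{DS}.

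\medskip\noindent\textsl{Outline:} Section \ref{SecSetup} lists the results we quote and discusses extensions over $H$. Section \ref{SecWeights} proves the weighted estimates. Section \ref{SecLin} compares the linearized operators. Theorems B and A are proved in Section \ref{SecMain}. The appendix contains a unique continuation lemma.

\medskip\noindent\textbf{Notation.} All pointwise norms, Hodge stars and volume forms are those of $g$. We write $\|\cdot\|_p$ for the $L^p(M)$ norm and $\la\cdot,\cdot\ra$ for the $L^2$ pairing. We also write $\|b\|_f^2=\int_Mf|b|^2$ and $\|b\|_{1/f}^2=\int_Mf^{-1}|b|^2$, and $\la\cdot,\cdot\ra_f$ for the weighted pairing. The implied constants in $\lesssim$ and $O(\cdot)$ never depend on $\eps$. The trivial connection is $\theta$.

\section{The Two Floer Theories}\label{SecSetup}

Let $\cH_A=*d_A+dX_A$ be the Hessian of $\cC$. Gauge invariance gives
\begin{equation}\label{gaugeinv}
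d_A^*G(A)=0,\qquad \cH_Ad_A\varphi=[G(A),\varphi].
\end{equation}

\subsection{Quoted Results}

We use Floer's theory on the closed manifold \cite{Fl,Do}, Uhlenbeck's compactness theorem \cite{U}, and the following facts.

\begin{description}
\item[(F1)] \cite[Appendix D]{SW} The form $X(A)$ is supported in a fixed compact subset of $\operatorname{int}Y$, and depends only on the restriction of $A$ to that set. The map $X$ is smooth in each $C^k$ topology. Uniformly in $A$, and for $1/p=1/q+1/r$,
$$\|X(A)\|_\infty\lesssim1,\quad\|dX_Aa\|_p\lesssim\|a\|_{L^p(Y)},\quad\|d^2X_A(a,b)\|_p\lesssim\|a\|_{L^q(Y)}\|b\|_{L^r(Y)}.$$

\item[(F2)] \cite[Sections 2, 3, 6]{SW} For $A\in\cA(Y,\cL)$, the space $T_A\cL$ is Lagrangian. It consists of the restrictions to $\Sigma$ of the closed $1$-forms for a flat extension of $A|_\Sigma$ to $H$. The operator $S^0_A(a,\varphi)=(\cH_Aa-d_A\varphi,-d_A^*a)$ is self-adjoint with compact resolvent on the $H^1$ pairs satisfying
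\begin{equation}\label{BC}
*a|_\Sigma=0,\qquad a|_\Sigma\in\overline{T_A\cL}.
\end{equation}
Let $A(t)$ be a path in $\cA(Y,\cL)$ with limits $A^\pm$, and let $\kappa$ be a real number with $S^0_{A^\pm}+\kappa$ invertible. Then $\pm\nabla_t+S^0_A+\kappa$ are mutually adjoint Fredholm operators on the $H^1(\R\times Y)$ pairs satisfying (\ref{BC}) for almost every $t$. They obey elliptic estimates and regularity in every $H^k$.

\item[(F3)] \cite{W1}, \cite[Theorem 1.5]{W2}, \cite[Sections 5, 7, Appendix D]{SW} Consider a finite energy solution of (\ref{BVP}) that is $W^{1,3}_{\rm loc}$ away from finitely many interior points and finitely many slices $\{t\}\times\Sigma$. It is gauge equivalent to a smooth solution on all of $\R\times Y$. If the critical points are nondegenerate, then in temporal gauge it converges exponentially to critical points at both ends.

\item[(F4)] \cite[Section 6]{SW} The \textit{index} of a path between nondegenerate critical points $\alpha^\pm$ is the virtual dimension of the corresponding moduli space, before dividing by translation. It is the index of $\nabla_t+S^0_A+\kappa$, where $\kappa=0$ if both limits are irreducible. If exactly one limit is $\theta$, then $\kappa$ is small, with the sign that imposes exponential decay at that end. The index depends only on $\alpha^\pm$ and on the drop $E$ of $\cC$ along the path, and we write it as $\ind_0(\alpha^-,\alpha^+,E)$. Here $E\equiv\cC(\alpha^-)-\cC(\alpha^+)$ modulo $4\pi^2$. The index increases by $8$ when $E$ increases by $4\pi^2$. It is additive under catenation, with an additional $3$ for each break at $\theta$. The constant path has index $0$, or $-3$ at $\theta$. The same statements hold for the index $\ind_\eps$ on $(M,g_\eps)$.

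\item[(F5)] \cite[Sections 8--11]{SW} The pair $(g,h)$ is \textit{regular} if all critical points are nondegenerate, $\theta$ is the only reducible one, and all nonconstant trajectories of index at most $7$ are cut out transversely. Nondegenerate means that $\ker S^0_A$ is zero, or consists of the constants $(0,\varphi)$ when $A=\theta$. Arbitrarily small regular $h$ exist. For these, there are finitely many critical points, every nonconstant trajectory has index at least one, and there are finitely many of index one between irreducibles, up to gauge and translation. Their signed count defines the complex whose homology is $HF_*(Y,\cL)$.
\end{description}

From now on $(g,h)$ is regular, and $h$ is small enough to be admissible in Floer's theory on $M$. By (F1),
\begin{equation}\label{Taylor}
\|G(A+a)-G(A)-\cH_Aa\|_{3/2}\lesssim\|a\|_3^2,\qquad|\la(\partial_t\cH_A)a,a\ra|\lesssim\|\partial_tA\|_3\|a\|_3^2 .
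\end{equation}

\subsection{Extensions over the Handlebodies}

Since $H$ retracts onto a graph, every flat connection $A$ on $H$ has $H^2(H;\operatorname{ad}A)=0$, and dually $H^1(H,\Sigma;\operatorname{ad}A)=0$. So the Hodge Laplacian on $1$-forms with relative boundary conditions is invertible. This holds whether or not $A$ is reducible. It follows that every $1$-form on $H$ can be written as
\begin{equation}\label{Hodge}
d_A\zeta+*d_Ab,\qquad\zeta|_\Sigma=0,
\end{equation}
where $\zeta$ and $b$ gain a derivative and depend smoothly on $A$. Likewise, each element of $T_A\cL$ has a unique closed and coclosed extension to $H$.

The map $\pi_1(\Sigma)\to\pi_1(H)$ is onto for each component, and gauge transformations extend from $\Sigma$ to $H$. Hence the flat extension of an element of $\cL$ is unique up to gauge transformations that are trivial on $\Sigma$. Critical points are flat near $\Sigma$, so they extend smoothly. Thus restriction identifies the critical points on $M$ with those on $\cA(Y,\cL)$, modulo gauge.

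A form on $M$ or $\R\times M$ is \textit{piecewise smooth} if it is smooth on each side of $\Sigma$ and the two pullbacks to $\Sigma$ (or $\R\times\Sigma$) agree. Its exterior derivative then has no singular part. By a \textit{path} we mean a smooth connection $\bA$ on $\R\times Y$, with slices in $\cA(Y,\cL)$, that converges exponentially to critical points. Based holonomy makes the space of flat connections on $H$ a bundle over a product of copies of $SU(2)$. Using its local sections, we see that every path has a piecewise smooth \textit{extension} $\hat\bA$ to $\R\times M$ that is flat on each $\{t\}\times H$ and converges exponentially to smooth critical points.

To obtain smooth connections, we mollify. Choose a vector field that points into $Y$ along $\Sigma$, and average the pullbacks of a piecewise smooth form under its flow over times in $(0,\sigma)$, against a bump function. The result is smooth, and the operation commutes with $d$. As $\sigma\to0$, the result converges smoothly on $Y$, and boundedly almost everywhere on $H$. We apply this to the difference between a piecewise smooth connection and a smooth one with the same limits. For fixed $\eps$, taking $\sigma$ small changes the weighted curvature norms used below by as little as we please. We call the result, with such a $\sigma=\sigma(\eps)$, a \textit{smoothing}.

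\section{Weighted Estimates}\label{SecWeights}

Let $x$ be the signed distance to $\Sigma$, positive in $H$, and fix $\ell_0\le1$ so that $x$ is smooth on the collar $|x|\le4\ell_0$. Put $y=\eps^8-x$, and let $H_\eps\subset H$ be the region $y\le0$. Fix smooth nondecreasing functions $\chi_1,\chi_2$, equal to $1$ on $[1,\infty)$, with $\chi_1(s)=0$ and $\chi_2(s)=s$ for $s\le1/2$. Define $f$ by
$$f^2=\eps^2+(1-\eps^2)\,\chi_1(y/\eps^{10})\,\chi_2(y/\eps^8).$$
Then $f=1$ on $Y$, $f=\eps$ on $H_\eps$, and $f$ is a nondecreasing function of $y$. For $y>0$, $f^2$ is comparable to $\min(1,\eps^2+y/\eps^8)$, and
\begin{equation}\label{profile}
yf'(y)\lesssim f(y),\qquad f(y)\gtrsim(y/r)^{1/2}f(r)\quad(0<y\le r).
\end{equation}

In the collar, write a $1$-form as $b=b_T+b_\nu\,dx$. Define
$$\delta_Ab=f^{-1}d_A^*(fb),\qquad\nabla^fb=\nabla_Ab+f^{-1}(\partial_xf)\,b_\nu\,dx\otimes dx .$$
Thus $\nabla^fb$ is obtained from $\nabla_Ab$ by replacing the entry $\nabla_xb_\nu$ by $f^{-1}\nabla_x(fb_\nu)$, and its trace is $-\delta_Ab$.

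\begin{Lemma}\label{LemmaBasic}
Let $A$ be any connection on $M$, $b$ a $1$-form, $\varphi$ a $0$-form and $u$ a real function. Let $w\ge0$ be a Lipschitz function that is a monotone function of $x$ for $|x|\le2\ell_0$ and locally constant elsewhere. With constants independent of $A$, $w$ and $\eps$,
\begin{align}
\|\nabla^fb\|_f^2&\lesssim\int f\big(|d_Ab|^2+|\delta_Ab|^2+(1+|F_A|)|b|^2\big),\label{Weitz}\\
\|w^{1/2}u\|_6^2&\lesssim\int w(|\nabla u|^2+u^2),\label{Sobw}\\
\|f^{1/2}b\|_6&\lesssim\|\nabla^fb\|_f+\|b\|_f,\label{Sobb}\\
\|f^{1/2}\varphi\|_6&\lesssim\|d_A\varphi\|_f+\|\varphi\|_{L^2(Y)}.\label{Sobphi}
\end{align}
\end{Lemma}

\begin{proof}
Using a fixed partition of unity, it suffices to prove the first three inequalities in a product chart of the collar. Let $T=\nabla^fb$. In an orthonormal frame containing $\partial_x$,
\begin{equation}\label{minors}
|T|^2=|d_Ab|^2+|\delta_Ab|^2+\sum_{i\ne j}\big(\la T_{ij},T_{ji}\ra-\la T_{ii},T_{jj}\ra\big).
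\end{equation}
Multiply by $f$ and integrate. When $i$ and $j$ are both tangential, integrate by parts along the level sets of $x$, on which $f$ is constant. Up to lower order terms, the other summands are
$$\la\nabla_xb_i,\nabla_i(fb_\nu)\ra-\la\nabla_x(fb_\nu),\nabla_ib_i\ra,$$
and we integrate these by parts keeping $fb_\nu$ together. In both cases the second derivatives combine into curvature. What remains is bounded by $f|b|\big(|T|+(1+|F_A|)|b|\big)$. This proves (\ref{Weitz}).

The Gagliardo--Nirenberg proof of the Sobolev inequality for a compactly supported $U\ge0$ bounds $U^4$ by integrating its derivative along each coordinate line. It therefore needs only a one-sided bound for each partial derivative. For $U=w^{1/2}|u|$, the term containing $\partial_xw$ has a sign and can be dropped. This proves (\ref{Sobw}). The same argument for $f^{1/2}|b_T|$ and $f^{-1/2}|fb_\nu|$ proves (\ref{Sobb}).

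Finally, each nonempty set $\{f>s\}$ is either $M$, or $Y$ with a thin collar attached. On these sets, $\int u^2\lesssim\int|\nabla u|^2+\int_Yu^2$ uniformly. Integrate over $s\in(0,1)$ with $u=|\varphi|$, and apply Kato's inequality and (\ref{Sobw}). This gives (\ref{Sobphi}).
\end{proof}

We now come to the main estimate.

\begin{Proposition}\label{PropKey}
There is $\eta_0>0$ such that the following holds for all small $\eps$. Let $A$ be a connection on $M$, and put $K=1+\|F_A\|_{1/f}^2$. Suppose that a $1$-form $b$ satisfies
$$|d_Ab|+|\delta_Ab|\le\beta+k|b|$$
for functions $\beta,k\ge0$ with $\|k\|_3\le\eta_0$. Then
\begin{equation}\label{key}
\|b\|_3^2\lesssim\|b\|_f\big(K\|b\|_f+\|\beta\|_{1/f}\big),\qquad\|\nabla^fb\|_f\lesssim K\|b\|_f+\|\beta\|_{1/f}.
\end{equation}
\end{Proposition}

\begin{proof}
Let $\tau\ge\tau_0K$, where $\tau_0$ is a large constant, and put
$$N=\tau\|b\|_f^2+\tau^{-1}\|\beta\|_{1/f}^2 .$$
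We will show that $\|b\|_3^2+\tau^{-1}\|\nabla^fb\|_f^2\lesssim N$. Taking $\tau=\max(\tau_0K,\|\beta\|_{1/f}/\|b\|_f)$ then gives (\ref{key}).

Define $r>0$ by $\tau rf(r)=1$, where $f$ is regarded as a function of $y$. Then $r\le\max(\eps^8,1/\tau)$ is small. Let $\ell=\min(\ell_0,1/(\tau\eps))$, and set
$$\omega=\frac1{\tau\max(f,f(r))^2},\qquad\rho_1=\omega f,\qquad\rho_2=\begin{cases}\ell\chi_2(-y/\ell)&\text{on }H_\eps,\\0&\text{elsewhere.}\end{cases}$$
The weight $\rho=\rho_1+\rho_2$ satisfies $f/\tau\le\rho\le2/(\tau f)$. We will estimate
$$J=\|b\|_3^2+\|\rho^{1/2}b\|_6^2+\int\rho|\nabla^fb|^2 .$$
Put $\sigma=\eta_0+\tau_0^{-1/2}$, and define
$$N_1=N+\sigma J,\qquad N_2=N_1+\|b\|_{L^2(H_\eps)}^2 .$$
By H\"older's inequality,
$$\int\rho|F_A||b|^2\le\|F_A\|_{1/f}\Big(\int f\rho^2|b|^4\Big)^{1/2}\lesssim\tau^{-1/2}\|F_A\|_{1/f}\|b\|_3\|\rho^{1/2}b\|_6\le\sigma J .$$
Also $\int\rho k^2|b|^2\le\eta_0^2J$ and $\int k|b|^2\le\eta_0J$. Hence
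\begin{equation}\label{errors}
\int\rho\big(|d_Ab|^2+|\delta_Ab|^2+|F_A||b|^2\big)+\int|b|\big(|d_Ab|+|\delta_Ab|\big)\lesssim N_1 .
\end{equation}

\step{One} We treat the region $y\ge r$, which includes the part of $Y$ outside the collar. We have $\omega\le\tau r^2\le\tau$. The function $\omega$ is constant for $y\le r$, and for $y\ge r$, (\ref{profile}) gives $|\nabla\omega^{1/2}|^2\lesssim1/(\tau y^2f^2)\le\tau$. Applying (\ref{Weitz}) and (\ref{Sobb}) to $\omega^{1/2}b$, we obtain
\begin{equation}\label{rho1}
\int\rho_1|\nabla^fb|^2+\|\rho_1^{1/2}b\|_6^2\lesssim N_1 .
\end{equation}
Since $\rho_1=1/(\tau f)$ on our region,
$$\int_{y\ge r}|b|^3\le\|(\tau f)^{1/2}b\|_2^{3/2}\|\rho_1^{1/2}b\|_6^{3/2}\lesssim N_1^{3/2}.$$

\step{Two} We treat the slab $0\le y\le r$. Let $\|\cdot\|_y$ be the $L^2$ norm on a level surface of $y$. By (\ref{profile}),
$$\int_0^r\rho_1^{-1}dy=\tau f(r)^2\int_0^rf^{-1}dy\lesssim\tau rf(r)=1 .$$
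So (\ref{rho1}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{L1}
\int_0^r\|\nabla^fb\|_y\,dy\lesssim N_1^{1/2}.
\end{equation}
On $[r/2,r]$ we have $f\gtrsim f(r)$, so the average of $\|b\|_y^2$ over this interval is $\lesssim\tau\|b\|_f^2$. Since $|\partial_y|b_T||\le|\nabla^fb|$, it follows that
\begin{equation}\label{trace}
\sup_{0\le y\le r}\|b_T\|_y^2\lesssim N_1 .
\end{equation}

For the normal component we use a Rellich identity. On $H_\eps$, where $f$ is constant, the tensor $\la b_i,b_j\ra-\frac12|b|^2g_{ij}$ has divergence bounded by a multiple of $|b|(|d_Ab|+|\delta_Ab|)$. Contract it with a fixed vector field equal to $\partial_x$ on the collar, and integrate over $H_\eps$. The boundary term is $\frac12\int_{\partial H_\eps}(|b_\nu|^2-|b_T|^2)$, up to sign. By (\ref{errors}) and (\ref{trace}),
\begin{equation}\label{Rellich}
\int_{\partial H_\eps}|b|^2\lesssim N_2 .
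\end{equation}
Now integrate $|\partial_y|fb_\nu||\le f|\nabla^fb|$ from $0$ to $y$. Because $f$ is nondecreasing, we get $|b_\nu(y)|\le|b_\nu(0)|+\int_0^y|\nabla^fb|$. Hence $\sup_{0\le y\le r}\|b\|_y^2\lesssim N_2$. On a surface, $\int|u|^3\lesssim\|u\|_{L^2}^2\|u\|_{H^1}$. Applying this to $u=|b|$ on each level and using (\ref{L1}), we find
$$\int_{0\le y\le r}|b|^3\lesssim N_2^{3/2}.$$

\step{Three} We treat $H_\eps$, on which $\nabla^f=\nabla_A$. Note that $\ell^{-1}\int_{H_\eps}|b|^2\lesssim N_2$. Up to terms of size $(1+|F_A|)|b|^2$, the sum in (\ref{minors}) is the divergence of the vector field
$$U_i=\nabla_j\la b_i,b_j\ra+2\la b_i,d_A^*b\ra .$$
Multiply (\ref{minors}) by $\rho_2$, which vanishes on $\partial H_\eps$, and integrate by parts, twice for the first term of $U$. Since $|\nabla\rho_2|\lesssim1$ and $|\nabla^2\rho_2|\lesssim\ell^{-1}$, the estimates (\ref{errors}) and (\ref{Rellich}) bound all the resulting terms. Together with (\ref{Sobw}), this gives
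$$\int\rho_2|\nabla_Ab|^2+\|\rho_2^{1/2}b\|_6^2\lesssim N_2 .$$
We have $\partial_x\rho_2+\ell^{-1}\rho_2\ge1/2$ on $H_\eps$. Another integration by parts therefore yields
$$\int_{H_\eps}|b|^3\lesssim\int\rho_2|b|^2\big(|\nabla_Ab|+\ell^{-1}|b|\big)\lesssim\|b\|_{L^3(H_\eps)}\,\|\rho_2^{1/2}b\|_6\,N_2^{1/2}.$$
Thus $\|b\|_{L^3(H_\eps)}^2\lesssim N_2$. The three steps show that $J\lesssim N_2$. For small $\sigma$, we conclude that
\begin{equation}\label{almost}
J\lesssim N+\|b\|_{L^2(H_\eps)}^2 .
\end{equation}

\step{Four} It remains to show that $\|b\|_{L^2(H_\eps)}^2\lesssim N$ when $\sigma$ is small enough. Otherwise there is a sequence of data with $\sigma\to0$, $N\to0$ and $\|b\|_{L^2(H_\eps)}=1$. By (\ref{almost}), $J$ is bounded, so $N_1\to0$. By (\ref{trace}), $b_T\to0$ in $L^2(\partial H_\eps)$. Moreover $\tau\eps\le N\to0$, and so
$$\|F_A\|_{L^2(H_\eps)}^2\le\tau\eps\to0,\qquad\|\beta\|_{L^2(H_\eps)}^2\le\tau\eps N\to0 .$$
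Hence $d_Ab$ and $d_A^*b$ tend to zero in $L^{3/2}(H_\eps)$.

Identify $H_\eps$ with $H$ by diffeomorphisms converging to the identity. By Uhlenbeck's theorem, we may assume that $A$ converges weakly in $H^1(H)$ to a smooth flat connection $A_\infty$. The forms $b$ are bounded in $L^3(H)$ and locally in $H^1$ in the interior. So a subsequence converges in $L^2(H)$ to a form of norm one. By Stokes' theorem, this limit is orthogonal to all forms (\ref{Hodge}) for $A_\infty$. It therefore vanishes, which is a contradiction.
\end{proof}

\section{Linear Estimates}\label{SecLin}

In this section $\eps_n\to0$, and $f$ stands for $f_{\eps_n}$. We pass to subsequences freely. For a pair $\xi=(a,\varphi)$ on $M$, the $L^2$ norm of the metric $g_\eps$ and the extended Hessian are
$$|\xi|_\eps^2=\|a\|_f^2+\|f\varphi\|_f^2,\qquad S_A\xi=\big(f^{-1}\cH_Aa-d_A\varphi,\ -f^{-2}\delta_Aa\big).$$
The operator $S_A$ is symmetric for this norm. Define
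$$\gn\xi^2=|\xi|_\eps^2+\|d_Aa\|_{1/f}^2+\|\delta_Aa\|_{1/f}^2+\|d_A\varphi\|_f^2 .$$
If $\|F_A\|_{1/f}$ is bounded, then (\ref{key}) and (\ref{Sobphi}) give
\begin{equation}\label{graph}
\|a\|_3^2\lesssim|\xi|_\eps\gn\xi,\qquad\|\nabla^fa\|_f+\|f^{1/2}\varphi\|_6\lesssim\gn\xi .
\end{equation}
By (\ref{gaugeinv}), the cross term in $|S_A\xi|_\eps^2$ is $-2\la a,[G(A),\varphi]\ra$, which is $O(|\xi|_\eps^{1/2}\gn\xi^{3/2})$. Hence $\gn\xi$ is comparable to $|\xi|_\eps+|S_A\xi|_\eps$. Since $f\to0$ in every $L^p(H)$ with $p<\infty$, we also have
\begin{equation}\label{nomass}
\int_H\big(f|a|^2+f^3|\varphi|^2\big)=o(1)\big(\|a\|_3^2+\|f^{1/2}\varphi\|_6^2\big),\qquad\|\gamma\|_{L^1(H)}=o(1)\|\gamma\|_{1/f}
\end{equation}
for every form $\gamma$.

\subsection{Limits on a Slice}

If $\|F_{A_n}\|_{1/f}$ is bounded, then modulo gauge a subsequence of $A_n$ converges weakly in $H^1(M)$, and hence strongly in $L^4(M)$ and $L^3(\Sigma)$. The limit is flat on $H$ by (\ref{nomass}). Recall also that if two gauge equivalent sequences converge in $L^p$, with $p$ greater than the dimension, then the gauge transformations subconverge in $W^{1,p}$.

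\begin{Lemma}\label{LemmaSlice}
Suppose that $\|F_{A_n}\|_{1/f}$ is bounded and $A_n\to A\in\cA(Y,\cL)$ in $L^4(Y)$. Let $a_n$ satisfy the hypothesis of Proposition \ref{PropKey} with functions $\beta_n,k_n$, where $\|a_n\|_f$ and $\|\beta_n\|_{1/f}$ are bounded. Then $\int_Hf|a_n|^2\to0$, and a subsequence converges weakly in $H^1(Y)$ to a form $a$ with $*a|_\Sigma=0$. If $\|k_n\|_3\to0$, then $a$ satisfies both conditions in (\ref{BC}).
\end{Lemma}

\begin{proof}
By (\ref{key}), $a_n$ is bounded in $L^3(M)$ and in $H^1(Y)$, and (\ref{nomass}) gives the first claim. By the remarks above, we may choose the gauge on $H$ so that $A_n$ converges in $L^4(M)$ to a piecewise smooth flat extension $\hat A$ of $A$.

For a smooth $0$-form $\psi$ on $M$, we have $\la a_n,d_{A_n}\psi\ra_f=\la\delta_{A_n}a_n,\psi\ra_f$. The integrals over $H$ tend to zero. So $\int_Y\la a,d_A\psi\ra=\int_Y\la d_A^*a,\psi\ra$, which says that $*a|_\Sigma=0$.

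Now let $b$ be a smooth $1$-form on $M$ with $d_{\hat A}b=0$ on $H$, and pass to the limit in
$$\int_M\la d_{A_n}a_n\wedge b\ra=\int_M\la a_n\wedge d_{A_n}b\ra .$$
If $\|k_n\|_3\to0$, then $d_{A_n}a_n\to0$ in $L^1(H)$, and again the integrals over $H$ tend to zero. Stokes' theorem on $Y$ gives $\int_\Sigma\la a\wedge b\ra=0$. By (F2), $a|_\Sigma\in\overline{T_A\cL}$.
\end{proof}

Suppose, in this situation, that $|\xi_n|_\eps=1$ and $(S_{A_n}+\kappa_n)\xi_n\to0$ with $\kappa_n\to\kappa$. Then the lemma and (\ref{graph}) produce a limit of norm one in $\ker(S^0_A+\kappa)$. We draw two conclusions. First,
\begin{equation}\label{gap}
\gn\xi\lesssim|(S_{A_n}+\kappa)\xi|_\eps\quad\text{for large }n,\text{ if }S_A^0+\kappa\text{ is invertible.}
\end{equation}
Second, there is $\kappa_0>0$ such that, for small $\eps$, the operator $S_A$ at a critical point has no spectrum in $[-\kappa_0,\kappa_0]$, except for the constants at $\theta$. (At $\theta$, apply the argument to eigenvectors orthogonal to the constants.) So the critical points are nondegenerate on $M$, and a single $\kappa$ can be used in (F4) for all small $\eps$.

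\subsection{Limits on the Cylinder}

\begin{Def}\label{DefTame}
Let $\bA_n$ be smooth connections on $\R\times M$, each converging to critical points at the ends, and put $\mu_n(t)=\|B_n(t)\|_3$. We say that $\bA_n$ \textit{converges tamely} to a path $\bA$ with limits $A^\pm$ if the following hold.
\begin{enumerate}
\item[(T1)] $\|F_{A_n(t)}\|_{1/f}$ is bounded uniformly in $n$ and $t$.
\item[(T2)] $\int_\R\mu_n^2$ is bounded, and $\lim_{T\to\infty}\limsup_n\int_{|t|>T}\mu_n^2=0$.
\item[(T3)] In suitable gauges, $\bA_n\to\bA$ weakly in $W^{1,3}(I\times Y)$ for every compact interval $I$. Moreover $A_n(t_n)\to A^\pm$ modulo gauge in $L^4(Y)$ whenever $t_n\to\pm\infty$.
\end{enumerate}
\end{Def}

Weak convergence in $W^{1,3}(I\times Y)$ implies convergence in $C^0(I,L^4(Y))$ and in $C^0(I,L^3(\Sigma))$. The smoothings of an extension of $\bA$ converge tamely to $\bA$.

Fix a tamely convergent sequence, and fix $\kappa$ with $S^0_{A^\pm}+\kappa$ invertible. Put
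$$D_n=\nabla_t+S_{A_n}+\kappa,\qquad D_0=\nabla_t+S_A^0+\kappa,$$
$$\|\xi\|^2=\int|\xi|_\eps^2\,dt,\qquad\|\xi\|_W^2=\int\big(\gn\xi^2+|\nabla_t\xi|_\eps^2\big)dt .$$
For $\kappa=0$, $D_n$ is the usual linearization of (\ref{ASD}) with Coulomb gauge fixing. We extend sections on $\R\times Y$ by zero, so that they can be compared with sections on $\R\times M$ in the norm $\|\cdot\|$. Note that $\sup_t|\xi|_\eps^2\le2\|\xi\|\,\|\xi\|_W$.

\begin{Proposition}\label{PropLin}
Let $V$ be a finite dimensional space of smooth sections compactly supported in $\R\times\operatorname{int}Y$ such that $D_0\oplus V:(\xi,v)\mapsto D_0\xi+v$ is onto. For large $n$:
\begin{enumerate}
\item[(i)] $D_n\oplus V$ has a right inverse that is uniformly bounded from $\|\cdot\|$ to $\|\cdot\|_W$;
\item[(ii)] $\ind D_n=\ind D_0$;
\item[(iii)] restriction to $\R\times Y$, followed by $L^2$ projection, is an isomorphism
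$$\pi_n:\ker(D_n\oplus V)\to\ker(D_0\oplus V),$$
and it moves unit vectors by $o(1)$ in the norm $\|\cdot\|$.
\end{enumerate}
\end{Proposition}

\begin{proof}
In temporal gauge, $\|D_n\xi\|^2=\|\partial_t\xi\|^2+\|(S+\kappa)\xi\|^2-\int\la(\partial_tS)\xi,\xi\ra_\eps\,dt$. By (\ref{Taylor}) and (\ref{graph}),
$$|\la(\partial_tS)\xi,\xi\ra_\eps|\lesssim\mu_n\big(\|a\|_3^2+\|a\|_f\|f^{1/2}\varphi\|_6\big)\lesssim\mu_n|\xi|_\eps\gn\xi .$$
By (T3), the estimate (\ref{gap}) holds uniformly for $|t|\ge T_0$ and large $n$, for some $T_0$. Therefore
\begin{equation}\label{semiFred}
\|\xi\|_W^2\lesssim\|D_n\xi\|^2+\int\big(1_{[-T_0,T_0]}+\mu_n^2\big)|\xi|_\eps^2\,dt .
\end{equation}
Using (T2) and the bound for $\sup_t|\xi|_\eps$, we deduce that $\|\xi\|_W\lesssim\|D_n\xi\|+\|\xi\|$.

Next, let $\|\xi_n\|_W$ be bounded. Then $\xi_n$ is bounded in each $H^1(I\times Y)$, and a subsequence converges there weakly to some $\xi\in H^1(\R\times Y)$. The convergence is strong in $L^2(I\times Y)$, and the part of $\|\xi_n\|$ over $H$ tends to zero by (\ref{nomass}). Interpolating with the bound for $\nabla_t\xi_n$, we get
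\begin{equation}\label{unif}
\sup_{t\in I}|\xi_n-\xi|_\eps\to0\quad\text{for every compact }I .
\end{equation}
By Fatou's lemma, $\liminf\gn{\xi_n(t)}<\infty$ for almost every $t$. For these $t$, Lemma \ref{LemmaSlice} shows that $\xi(t)$ satisfies (\ref{BC}). So $\xi$ is in the domain of $D_0$, and $D_n\xi_n\to D_0\xi$ as distributions on $\R\times\operatorname{int}Y$.

Suppose in addition that $D_n\xi_n$ converges in the norm $\|\cdot\|$ to a section on $\R\times Y$. Apply (\ref{semiFred}) to the product of $\xi_n$ with a cutoff that vanishes on $[-T,T]$ and has slope $O(1/T)$. By (T2), the tails of $\xi_n$ are uniformly small, and hence $\|\xi_n-\xi\|\to0$.

All of this applies equally to the adjoint $D_n^*=-\nabla_t+S_{A_n}+\kappa$. Since no nonzero element of $\ker D_0^*$ is orthogonal to $V$, an argument by contradiction gives $\|\xi\|\lesssim\|D_n^*\xi\|+\|\mathrm{pr}_V\xi\|$. This proves (i). Likewise, every sequence of unit vectors in $\ker(D_n\oplus V)$ subconverges in norm to an element of $\ker(D_0\oplus V)$. So $\pi_n$ moves unit vectors by $o(1)$. In particular it is injective, and $\ind D_n\le\ind D_0$. The same argument for the adjoints gives $\ind D_n^*\le\ind D_0^*$. This proves (ii) and (iii).
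\end{proof}

Any two critical points are joined by a path, because $\cL$ is connected. Apply (ii) to the smoothings of an extension of one path for each pair. By (F4), we obtain
\begin{equation}\label{index}
\ind_\eps(\alpha^-,\alpha^+,E)=\ind_0(\alpha^-,\alpha^+,E)
\end{equation}
for all $\alpha^\pm$ and $E$, once $\eps$ is small. (When $\alpha^-=\alpha^+=\theta$, both sides equal $2E/\pi^2-3$.) This completes the proof of Theorem A(i).

\section{Proofs of the Main Theorems}\label{SecMain}

\subsection{Compactness}

\begin{proof}[Proof of Theorem B]
Work in temporal gauge, and put $\mu=\|B\|_3$ and $q=\|\partial_tB\|_f^2$. Differentiating (\ref{ASD}) gives $f\partial_tB=-\cH_AB$. Hence $e'=-2\la\cH_AB,B\ra$, and by (\ref{Taylor}),
$$e''=4q-2\la(\partial_t\cH_A)B,B\ra\ge4q-C\mu^3 .$$
By (\ref{gaugeinv}), $\delta_AB=0$. By (F1), $\|F_A\|_{1/f}^2\lesssim1+e$ and $\|d_AB\|_{1/f}^2\lesssim q+e$. So Proposition \ref{PropKey} gives
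\begin{equation}\label{mu}
\mu^2\lesssim e(1+e)+(eq)^{1/2}.
\end{equation}
By Young's inequality, $\mu^3$ is at most an arbitrarily small multiple of $q$ plus $C(e+e^3)$. Thus
\begin{equation}\label{ODE}
e''\ge q+\mu^3-C(e+e^3).
\end{equation}

The rest is the standard point-picking argument. Let $t_0$ maximize $(r-|t|)e(t)$, and put $m=e(t_0)$ and $s=(r-|t_0|)/2$. Then $re(0)\le2sm$, and $e\le2m$ on $[t_0-s,t_0+s]$. For $0<s'\le s$, (\ref{ODE}) implies
$$m\le\frac E{2s'}+Cs'^2(m+m^3).$$
Take $s'=\min(s,c/(1+m))$ for a small constant $c$, so that $ms'\le E$. If $s'=s$, then $re(0)\le2E$. Otherwise $m/(1+m)\le\hbar/c\le1/2$ for small $\hbar$. Then $s'\ge c/2$, and again $re(0)\lesssim E$.

Applying this on subintervals gives $e\lesssim E/r$ on $[-3r/4,3r/4]$. Multiplying (\ref{ODE}) by a cutoff supported there and integrating gives the second estimate.
\end{proof}

\begin{Proposition}\label{PropCompact}
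Let $\bA_n$ be $\eps_n$-trajectories, with $\eps_n\to0$, having fixed limits $\alpha^\pm$ and fixed energy $E>0$. Suppose $\ind_0(\alpha^-,\alpha^+,E)\le1$. Then this index is one, and a subsequence of translates converges tamely to a $0$-trajectory with the same limits and energy. Along this subsequence, $e_n$ is uniformly bounded.
\end{Proposition}

\begin{proof}
\textit{Step One:} We construct the limit of an arbitrary sequence of translates. Assume that the measures $e_n\,dt$ converge weakly, and let $Z$ be the finite set of atoms of mass at least $\hbar$. By Theorem B, on compact subsets of $\R\setminus Z$ the functions $e_n$ are bounded, and the curvature of $\bA_n$ over $Y$ is bounded in $L^3$. In the interior of $\R\times Y$, the energy is bounded and the self-dual curvature is bounded pointwise. So Uhlenbeck's theory gives a weak $W^{1,3}_{\rm loc}$ limit $\bA$, modulo gauge, on the complement of $Z\times\Sigma$ and of finitely many points of $Z\times\operatorname{int}Y$.

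For $t\notin Z$, the slices converge in $L^4(Y)$, so the limit solves $B+G(A)=0$. For such $t$, the norms $\|F_{A_n(t)}\|_{1/f}$ are bounded. By the remarks before Lemma \ref{LemmaSlice}, $A(t)|_\Sigma$ is $W^{1,3}$ gauge equivalent to an element of $\cL$. By (F3), $\bA$ extends to a smooth $0$-trajectory. The limit measure is at least the energy density of $\bA$ plus an atom of mass $\hbar$ at each point of $Z$.

\step{Two} We count energy and index. If $e_n(t_n)\to0$, then $A_n(t_n)$ subconverges modulo gauge to a critical point. Hence, for small $\eta\le\hbar$ and large $n$, Theorem B shows that $A_n(t)$ lies in one of a fixed collection of small disjoint $L^2$ neighborhoods of the critical orbits whenever $[t-1,t+1]$ carries energy less than $\eta$. Since the total energy is $E$, after passing to a subsequence the remaining times stay within bounded distance of finitely many mutually diverging sequences $t_n^1<\dots<t_n^m$, each consisting of such remaining times.

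Apply Step One to the translates by each $t_n^j$. Between consecutive $t_n^j$, the connection stays near a single critical point. So the limits form a chain of $0$-trajectories from $\alpha^-$ to $\alpha^+$. The total energy of the chain is at most $E$ and is congruent to $E$ modulo $4\pi^2$, so it equals $E-4\pi^2l$ with $l\ge0$.

Discard the constant pieces. If none remain, then $\alpha^-=\alpha^+$ and $l\ge1$, so the index is at least $5$ by (F4). This is excluded. Otherwise, by (F4), the index is at least $8l$ plus the sum of the indices of the pieces, and each of these is at least one by (F5). Hence $l=0$, and there is exactly one piece, of index one and energy $E$.

This piece accounts for all the energy. So $Z$ is empty, and $\lim_T\limsup_n\int_{|t|>T}e_n=0$ for the corresponding translates. Theorem B now bounds $e_n$ uniformly, which gives (T1). It also shows that $e_n(t_n)\to0$ when $|t_n|\to\infty$, which gives the second half of (T3). Finally, (\ref{mu}) and Theorem B give $\int_{|t|>T+1}\mu_n^2\lesssim\int_{|t|>T}e_n$ and $\int_\R\mu_n^2\lesssim E$. This is (T2).
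\end{proof}

\subsection{Existence}

In the next two subsections, $\bA$ is a $0$-trajectory of index one between irreducible critical points. By regularity, $D_0$ (with $\kappa=0$) is onto, and its kernel is spanned by $(B,0)$.

\begin{Proposition}\label{PropExist}
For small $\eps$ there is an $\eps$-trajectory $\bA^\eps$, with the same limits and energy as $\bA$, such that $\bA^\eps-\bA\to0$ in $H^1(\R\times Y)$ as $\eps\to0$.
\end{Proposition}

\begin{proof}
\textit{Step One:} We construct an approximate solution. In this step, $O(\eps^k)$ refers to every $H^m$ norm on $\R\times Y$ and on $\R\times H$. For a piecewise smooth connection $\bA'$, let $R$ equal $B'+G(A')$ on $Y$ and $\eps B'+*F_{A'}$ on $H$.

Choose an extension $\hat\bA$. By solving a Dirichlet problem for $\hat\Phi$ on each slice, we arrange that $d_{\hat A}^*\hat B=0$ on $H$. For $\bA'=\hat\bA$, we have $R=0$ on $Y$ and $R=\eps\hat B$ on $H$.

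Suppose inductively that $\bA'-\hat\bA=O(\eps)$ and $R=O(\eps^k)$, with $k\ge1$. On $H$, use (\ref{Hodge}) to write $R=d_{\hat A}\zeta+*d_{\hat A}b$ with $\zeta,b=O(\eps^k)$. In the initial case $k=1$ we have $\zeta=0$. Add $\zeta/\eps$ to $\Phi'$ on $H$; since $\zeta|_\Sigma=0$, the connection stays piecewise smooth. Extend $b$ over $Y$ and subtract it from $A'$. Now $R=O(\eps^{k+1})$ on $H$, while $R=O(\eps^k)$ on $Y$.

Next, solve $D_0(a,\varphi)=(-R|_Y,0)$ with $(a,\varphi)=O(\eps^k)$, using (F2). Since $a|_\Sigma\in T_A\cL$, the form $a$ has a $d_{\hat A}$-closed extension to $H$. Extend $\varphi$ arbitrarily, with the same bounds, and add $a+\varphi\,dt$ to $\bA'$. The new residual is $O(\eps^{k+1})$ on both sides, and we still have $\bA'-\hat\bA=O(\eps)$.

We stop when $R=O(\eps^5)$. The form $fB'+G(A')$ differs from $R$ only on the layer $0\le x\le\eps^8$, where the difference is $(f-\eps)B'$. Thus a smoothing $\bA_\eps$ of $\bA'$ satisfies
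\begin{equation}\label{residual}
\Big(\int\|fB_\eps+G(A_\eps)\|_{1/f}^2\,dt\Big)^{1/2}\lesssim\eps^4 .
\end{equation}
Since $F_{A'}=O(\eps)$ on $H$, the connections $\bA_\eps$ converge tamely to $\bA$.

\step{Two} We correct $\bA_\eps$ to a solution. Let $D_\eps$ be the operator of Section \ref{SecLin} for $\bA_\eps$. By Proposition \ref{PropLin}(i) with $V=0$, it has a uniformly bounded right inverse. Equation (\ref{ASD}) for $\bA_\eps+\xi$, together with the Coulomb gauge condition, has the form
$$D_\eps\xi+Q(\xi)=-\big(B_\eps+f^{-1}G(A_\eps),\,0\big).$$
Here $Q(0)=0$, and by (F1),
$$\|Q(\xi)-Q(\xi')\|\lesssim\eps^{-1/2}\big(\|\xi\|_{L^4}+\|\xi'\|_{L^4}\big)\|\xi-\xi'\|_{L^4},$$
where the $L^4$ norms are on $\R\times M$. Apply the four-dimensional Sobolev inequality to $|\varphi|$, to $|a_T|$ and $f|a_\nu|$ in the collar, and to $|a|$ elsewhere. Using (\ref{graph}) and $f\ge\eps$, we get $\|\xi\|_{L^4}\lesssim\eps^{-3/2}\|\xi\|_W$.

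So $Q$ has Lipschitz constant $O(\eps^{1/2})$ on a ball $\|\xi\|_W\le C\eps^4$. By (\ref{residual}), the contraction principle gives a solution in this ball. The connection $\bA^\eps=\bA_\eps+\xi$ is an $H^1_{\rm loc}$ solution in Coulomb gauge relative to a smooth connection, so it is smooth. Since $\xi\in H^1(\R\times M)$, it has the limits and energy of $\bA$. Finally, $\|\cdot\|_W$ controls the $H^1(\R\times Y)$ norm.
\end{proof}

The energy densities of $\bA^\eps$ converge in $L^1(\R)$ to that of $\bA$. So the translations in Proposition \ref{PropCompact} are bounded for this family, and $\bA^\eps$ converges tamely to $\bA$.

\subsection{Uniqueness}

\begin{Proposition}\label{PropUnique}
Let $\bA_n$ and $\bA_n'$ be $\eps_n$-trajectories with the limits and energy of $\bA$, and with uniformly bounded energy densities. Suppose both converge tamely to $\bA$. Then for large $n$ they agree up to gauge and translation.
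\end{Proposition}

\begin{proof}
Choose the time origin so that $B(0)\ne0$. No energy is lost in the limit, so $\int_{-\infty}^te_n$ and $\int_{-\infty}^te'_n$ both converge to $\int_{-\infty}^te$. After translating $\bA_n'$ by $o(1)$, we may therefore assume
\begin{equation}\label{normalize}
\int_{-\infty}^0e_n=\int_{-\infty}^0e_n' .
\end{equation}
Put both in temporal gauge, with the same limit at $-\infty$. We omit the index $n$ from $A_n,A_n',B_n,B_n'$ until Step Three.

By Lemma \ref{LemmaIrr}, the slices of the limit trajectory and its two ends form a compact set of irreducible connections on $Y$. So (T3) and (\ref{Sobphi}) give, for all $t$ and large $n$,
\begin{equation}\label{Poinc}
\|f^{1/2}\varphi\|_6\lesssim\|d_A\varphi\|_f .
\end{equation}
Fix a small constant $\eta>0$. We will use the following fact.

\medskip\noindent$(*)$\quad\textit{If $a=v^*A-A$ satisfies $\delta_Aa=0$ and $\|a\|_3\le\eta$, then $a=0$.}\medskip

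\noindent To prove it, regard $v$ as a matrix, so that $d_Av=va$, and let $\psi$ be its trace-free part. Testing $\delta_Aa=0$ against the trace-free part of $v^{-1}\psi$ gives
$$\|d_A\psi\|_f^2\lesssim\int f|a|^2|\psi|^2\le\eta^2\|f^{1/2}\psi\|_6^2 .$$
By (\ref{Poinc}), $\psi=0$, so $v=\pm1$. The same proof applies on $Y$ to the slices and ends of the limit trajectory, with the conditions $d_A^*a=0$ and $*a|_\Sigma=0$.

\step{One} We find a gauge for $\bA'_n$ in which $a=A'-A$ satisfies
\begin{equation}\label{slicegauge}
\delta_Aa=0\ \text{ for all }t,\qquad\sup_t\|a\|_3\to0\ \text{ as }n\to\infty .
\end{equation}
In any gauge, put $R=G(A')-G(A)=-f(B'-B)$. The norm $\|R\|_{1/f}$ is uniformly bounded. Since $d_Aa=F_{A'}-F_A-\frac12[a\wedge a]$, Proposition \ref{PropKey} applies with $k=C|a|$ whenever $\delta_Aa=0$ and $\|a\|_3\le\eta$. It gives
\begin{equation}\label{diff}
\|a\|_3^2\lesssim\|a\|_f\big(\|a\|_f+\|R\|_{1/f}\big),\qquad\|\nabla^fa\|_f\lesssim\|a\|_f+\|R\|_{1/f}.
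\end{equation}
For such $a$, the linearized gauge condition $\varphi\mapsto\delta_Ad_{A'}\varphi$ is invertible, because (\ref{Poinc}) implies
\begin{equation}\label{coercive}
\la d_{A'}\varphi,d_A\varphi\ra_f\ge\tfrac12\|d_A\varphi\|_f^2 .
\end{equation}

For fixed $n$, the implicit function theorem gives a gauge with $\delta_Aa=0$ for $t$ near $-\infty$, in which $a\to0$ as $t\to-\infty$. It can be continued smoothly in $t$ as long as $\|a\|_3\le\eta$. Indeed, (\ref{coercive}) gives openness, while (\ref{diff}) and elliptic bootstrapping bound all spatial derivatives of $a$ and of the gauge transformation.

Suppose that $\|a(t_n)\|_3$ is bounded below at some times $t_n$ in the range of this continuation. By (\ref{diff}), so is $\|a(t_n)\|_f$. By (T3), both $A(t_n)$ and $A'(t_n)$ subconverge modulo gauge on $Y$ to the same slice or end $A_*$ of the limit trajectory. Lemma \ref{LemmaSlice} then produces a nonzero limit $a_*$ with $d_{A_*}^*a_*=0$, $*a_*|_\Sigma=0$ and $\|a_*\|_{L^3(Y)}\le\eta$, such that $A_*+a_*$ is gauge equivalent to $A_*$. This contradicts $(*)$. So for large $n$ the gauge exists for all $t$, and (\ref{slicegauge}) holds. For fixed $n$, $(*)$ also shows that $a\to0$ smoothly as $t\to+\infty$.

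\step{Two} We estimate the difference. Write $\bA_n'=A'+\varphi\,dt$ in the new gauge, and put $\mu=\|B\|_3+\|B'\|_3$. Then
\begin{equation}\label{adot}
\partial_ta=B'-B+d_{A'}\varphi .
\end{equation}
Differentiate $\delta_Aa=0$, and use $\delta_AB=\delta_{A'}B'=0$. This gives $|\delta_Ad_{A'}\varphi|\lesssim|a|(|B|+|B'|)$. By (\ref{Poinc}) and (\ref{coercive}),
\begin{equation}\label{phi}
\|d_A\varphi\|_f+\|d_{A'}\varphi\|_f+\|f^{1/2}\varphi\|_6\lesssim\mu\|a\|_f .
\end{equation}
By (\ref{gaugeinv}), $\partial_tR=\cH_{A'}B'-\cH_AB+[G(A'),\varphi]$. By (\ref{Taylor}), both $\cH_{A'}a$ and $\cH_Aa$ differ from $R$ by $O(\|a\|_3^2)$ in $L^{3/2}$. Hence
\begin{align*}
\frac d{dt}\la R,a\ra&=-2\|R\|_{1/f}^2+O(\mu\|a\|_3^2)+\la R,d_{A'}\varphi\ra-\la[B',\varphi],a\ra_f\\
&\le-\|R\|_{1/f}^2+C(\mu+\mu^2)\|a\|_f^2,
\end{align*}
where we used (\ref{diff}) and (\ref{phi}). For fixed $n$, $\la R,a\ra$ tends to zero at both ends and $\mu$ decays exponentially. So
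$$\int\|R\|_{1/f}^2\,dt\lesssim\int(\mu+\mu^2)\|a\|_f^2\,dt<\infty .$$

There is $T_0$ such that $\|a\|_f\lesssim\|R\|_{1/f}$ for $|t|\ge T_0$ and large $n$. Otherwise, Lemma \ref{LemmaSlice} applied to $a/\|a\|_f$, together with (\ref{Taylor}) and (\ref{slicegauge}), would produce a nonzero element of $\ker S^0_{A^\pm}$. Combining these estimates with (\ref{adot}) and (\ref{phi}), and absorbing the term linear in $\mu$, we obtain
\begin{equation}\label{Wn}
w_n^2:=\int\big(\|a\|_f^2+\|R\|_{1/f}^2+\|\partial_ta\|_f^2+\|d_A\varphi\|_f^2\big)dt\lesssim\int\big(1_{[-T_0,T_0]}+\mu^2\big)\|a\|_f^2\,dt .
\end{equation}

\step{Three} We restore the index $n$, and show that $w_n=0$ for large $n$. Otherwise, consider $(a_n,\varphi_n)/w_n$ in the gauge of (T3). By (\ref{diff}), the argument leading to (\ref{unif}) applies to $a_n/w_n$. It gives a limit $a\in H^1(\R\times Y)$ satisfying (\ref{BC}) for almost every $t$, and $\varphi_n/w_n$ has a weak limit $\varphi\in L^2(\R,H^1(Y))$. By (\ref{Wn}), (\ref{unif}) and (T2), $a\neq0$. The quadratic terms disappear in the limit by (\ref{slicegauge}), and so
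$$\nabla_ta-d_A\varphi+\cH_Aa=0,\qquad d_A^*a=0 .$$

Pairing the first equation with $d_A\psi$ gives $\la d_A\varphi,d_A\psi\ra=-2\la a,[B,\psi]\ra$ on $Y$ for every $\psi$. Since the slices are irreducible, this Neumann problem determines $\varphi$ and shows that $\varphi\in H^1(\R\times Y)$. Solving a Neumann problem on $\R\times Y$, we find $\psi\in H^2$ such that $(a+d_A\psi,\varphi+\nabla_t\psi)\in\ker D_0$. Thus $a+d_A\psi=cB$ for a constant $c$. On each slice, both $a$ and $B$ are orthogonal to the image of $d_A$. Hence $a=cB$.

Finally, (\ref{normalize}) says that $\cC(A_n'(0))=\cC(A_n(0))$. By the trapezoid rule and (\ref{diff}), at $t=0$ we have
$$|\la B_n+B_n',a_n\ra_f|\lesssim\|a_n\|_3^3\lesssim\|a_n\|_f^{3/2}=o(w_n).$$
The forms $B_n(0)$ and $B_n'(0)$ are bounded in $\|\cdot\|_f$ and converge weakly on $Y$ to $B(0)$. Dividing by $w_n$ and using (\ref{unif}), we get $c\|B(0)\|_{L^2(Y)}^2=0$. So $a=0$, a contradiction. Hence $w_n=0$, and $\bA_n'=\bA_n$.
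\end{proof}

\subsection{Proof of Theorem A}

Part (i) was proved in Section \ref{SecLin}.

\step{One} We prove (ii). By (F4) and (\ref{index}), only finitely many triples $(\alpha^-,\alpha^+,E)$ with $E>0$ have index at most one, and they do not depend on $\eps$. If the index is at most zero, Proposition \ref{PropCompact} shows that there are no $\eps$-trajectories for small $\eps$.

Suppose that the index is one and that $\alpha^\pm$ are irreducible. Choose a representative $\bA$ of each of the finitely many classes of $0$-trajectories, and send it to $\bA^\eps$. This map is injective on classes for small $\eps$, since $\bA^\eps$ converges to $\bA$ with no loss of energy. If it failed to be onto along a sequence $\eps_n\to0$, then Proposition \ref{PropCompact} would show that a subsequence of the missed trajectories converges tamely to some $\bA$. This contradicts Proposition \ref{PropUnique}. Each $\bA^\eps$ is regular by Proposition \ref{PropLin}(i) with $V=0$.

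\step{Two} We compare orientations. In either theory, a coherent orientation assigns an orientation of the determinant line to each path between irreducible critical points. The assignment is invariant under homotopy and gauge transformations, is compatible with catenation, and is the canonical one for constant paths \cite{Do}, \cite[Section 10]{SW}. On $M$, the orientation sets for different metrics are identified by deformation.

Given a path $\bA$, choose an extension, smoothings depending continuously on $\eps$, and a space $V$ as in Proposition \ref{PropLin}. For small $\eps$, the isomorphism $\pi$ in that proposition identifies the orientations of $\det D_\eps$ with those of $\det D_0$. Call this identification $\iota$. It is unchanged if $V$ is enlarged. Since the proposition applies to every tamely convergent sequence, $\iota$ is locally constant in $\eps$, in $\bA$ and in the extension. It is gauge equivariant, and any two extensions are homotopic after a gauge transformation. For constant paths, both operators are invertible, so $\iota$ preserves the canonical orientations.

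Now take two paths that are constant outside compact intervals, and catenate them with a neck of length $T$. The gluing map between stabilized kernels is defined by cutting off in $t$, adding, and projecting. The proof that it is an isomorphism for $T\ge T_1$ \cite[Chapter 3]{Do} uses only bounds for the right inverses, and the fact that cutoffs of slope $O(1/T)$ commute with $D$ up to $O(1/T)$. By Proposition \ref{PropLin}(i), $T_1$ can be chosen independently of small $\eps\ge0$. For $T=T_1$, the kernels converge as $\eps\to0$ by Proposition \ref{PropLin}(iii), and hence so do the gluing maps. Thus $\iota$ commutes with catenation. It therefore carries a coherent orientation for $M$ to one for $(Y,\cL)$.

Let $\bA$ be a $0$-trajectory of index one. Its sign compares the orientation of $\ker D_0$ with $(B,0)$, and similarly for $\bA^\eps$. Join the smoothing of $\hat\bA$ linearly to $\bA_\eps$, and then join $\bA_\eps$ linearly to $\bA^\eps$. Along the first segment, every sequence converges tamely. Along the second, the $L^4$ bounds in Proposition \ref{PropExist} show that the operator changes by $O(\eps^{1/2})$ as a map from $\|\cdot\|_W$ to $\|\cdot\|$. So along both segments the operator is onto and $\pi$ is an isomorphism. Since $\pi(B^\eps,0)\to(B,0)$, the signs agree. This proves (iii).

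\step{Three} We pass to homology. Floer's construction asks for transversality of some further moduli spaces on $M$. It can be achieved by an arbitrarily small additional perturbation that vanishes near the critical points \cite{Fl,Do}. By (ii), every nonconstant trajectory for $(g_\eps,h)$ has index at least one. So trajectories of index one can neither break nor bubble as the additional perturbation tends to zero. As those for $(g_\eps,h)$ are regular, their signed count is unchanged. Hence the complex of $(g_\eps,h)$ computes $HF_*(M;\Z)$. By (i)--(iii), it is the complex of $(Y,\cL)$ with the induced coherent orientation.

It remains to see that the homology of the latter does not depend on the coherent orientation. Since $H$ retracts onto a graph, the space of connections on $M$ that are flat on $H$ is weakly contractible. So a path is determined up to homotopy and gauge by its limits and by $E$, or equivalently by its limits and its index. Two coherent orientations therefore differ by signs attached to the generators, and possibly by a further sign for each increase of the index by $8$. The former change the basis. The latter changes the sign of the differential in a single degree modulo $8$. Neither affects the graded homology groups. \qed

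\appendix
\section{Irreducibility along Trajectories}

Unique continuation for (\ref{BVP}) is studied in \cite[Section 8]{SW}. We give a direct proof of the statement we need, by the method of Agmon and Nirenberg \cite{AN}.

\begin{Lemma}\label{LemmaIrr}
If a $0$-trajectory has an irreducible limit at $-\infty$, then $d_{A(t)}$ is injective on $0$-forms over $Y$ for every $t$.
\end{Lemma}

\begin{proof}
Work in temporal gauge on $Y$, fix an extension $\hat\bA$, and suppose that $d_{A(t_0)}\psi=0$. Regard $\psi$ as independent of $t$ on $Y$, and extend it to $H$ as a $\hat A(t)$-harmonic section. Then $a=d_{\hat A}\psi$ is piecewise smooth, and it is closed and coclosed on $H$. On $Y$, (\ref{gaugeinv}) gives $\partial_ta=-\cH_Aa$. Let $\|\cdot\|_Y$ and $\|\cdot\|_H$ denote $L^2$ norms.

By (\ref{Hodge}), $a=*d_{\hat A}b$ on $H$, where $b$ extends to $M$ with $\|b\|_{H^1}\lesssim\|a\|_H$. Multiply $b$ by a cutoff that equals $1$ on $H$ and is supported within distance $s\le\ell_0$ of $H$. Stokes' theorem on $M$ gives
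$$\|a\|_H^2\lesssim\big(s^{1/2}\|d_Aa\|_Y+s^{-1/2}\|a\|_Y\big)\|a\|_H .$$
Optimizing in $s$, we get $\|a\|_H^2\lesssim\|a\|_Y(\|a\|_Y+\|\partial_ta\|_Y)$.

Put $m=\|a\|_Y^2$ and $P=\la\cH_{\hat A}a,a\ra_{L^2(M)}$. Since $\cH_{\hat A}a=0$ on $H$, we have $m'=-2P$. Since $\partial_t\hat A$ is bounded, we also have
$$P'\le-2\|\partial_ta\|_Y^2+C\big(\|a\|_Y^2+\|a\|_H^2\big).$$
Where $m>0$, put $\Lambda=P/m$ and $p=\|\partial_ta\|_Y/\sqrt m$. Then $|\Lambda|\le p$, and
$$\Lambda'\le-2(p^2-\Lambda^2)+C(1+p)\le C'(1+|\Lambda|).$$
So $\Lambda$ stays bounded above for finite forward time. As $(\log m)'=-2\Lambda$, the function $m$ cannot reach zero from a positive value. Since $m(t_0)=0$, it follows that $m(t)=0$ for all $t\le t_0$. Hence $d_{A^-}\psi=0$, and $\psi=0$.
\end{proof}

\end{document}
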